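\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\THH}{\operatorname{THH}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\gh}{\operatorname{gh}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\coker}{\operatorname{coker}}
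\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}

\title[THH of $\BPn$ at all heights]{Topological Hochschild homology of truncated\\ Brown--Peterson spectra at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine $\mathrm{THH}_\ast(\mathrm{BP}\langle n\rangle)$ as a $\mathrm{BP}\langle n\rangle_\ast$-module for every prime, every $n\geq1$, and every $\mathbb E_3$-$\mathrm{MU}$-algebra form. It is the direct sum of lattices of differential forms, generated by the coefficients of the logarithm of the formal group law, and a torsion module. We give a closed formula for the order of the torsion in each degree, and a presentation whose relations are computed recursively from the formal group law. The splitting and the formula for the order need only an $\mathbb E_1$-$\mathrm{MU}$-algebra structure, and they hold for a class of quotients of $\mathrm{MU}$ that includes $\mathrm{ku}$. We also prove a conjecture of D.~J.~Lee on the descent spectral sequence for $\mathrm{THH}(\mathrm{BP}\langle n\rangle)$, which therefore degenerates at the $E_2$-page.
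\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and previous works}
Trace methods approach the algebraic K-theory of a ring spectrum $R$ through the spectrum
\[
\THH(R)=R\otimes_{R\otimes R^{op}}R .
\]
Among the truncated Brown--Peterson spectra $\BPn$, its homotopy groups are known for $\Fp$ and $\Zp$ by B\"okstedt \cite{Bok}, and for the Adams summand $\BP\langle1\rangle$ by Angeltveit, Hill, and Lawson \cite{AHL}. Lee \cite{Lee} proved that
\[
\THH_\ast(\ku)=\mathbb Z[\beta]\oplus F\oplus T
\]
for an explicit torsion-free module $F$ and an explicit torsion module $T$. His tool is the descent spectral sequence for $\THH(R)\to\THH(R/\MU)$, whose $E_2$-page he computes by Bockstein spectral sequences. For $\ku$ this page has three rows, and there is no room for differentials. For $\BPn$ it has $n+2$ rows. Lee conjectured that all rows but the last come from $\THH(\MU)$, and observed that this would force degeneration \cite[\S6]{Lee}.

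In this paper we prove that conjecture and extend Lee's theorem to all heights and all primes. In place of Bockstein differentials we use a depth argument, which determines the first $n+1$ rows at once, and the duality of Witt vectors, which determines the last row.

\begin{remark}
For $n\geq2$, the earlier computations that we know of are with coefficients in a proper quotient of $\BPn$, or after a localization. Angelini-Knoll, Culver, and H\"oning \cite{AKCH} computed $\THH_\ast(\BPn;\Zp)$, under a hypothesis at odd primes, and $\THH_\ast(\BP\langle2\rangle;k(i))$ for $i=2$ and, at odd primes, for $i=1$. The closest result to ours is due to Angelini-Knoll and Chaminadour \cite{AKC}. They compute $\THH_\ast(\BP\langle2\rangle;\BP\langle1\rangle)$ for $\EE_3$-$\MU$-algebra forms at $p=2$, and conditionally at odd primes, and they leave the remaining Bockstein spectral sequence to future work. They also report a second computation of $\THH_\ast(\ku)$, due to Chaminadour.
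\end{remark}

\begin{remark}
Descent along $\THH(\MU)\to\MU$ was introduced in this context by Hahn and Wilson \cite{HW}, and it gives the motivic filtration of \cite{HRW}. For $\BPn$, the vanishing line of Proposition \ref{prop:vanishing} follows from \cite[Prop.~6.1.6]{HW} for $\EE_3$-forms and from \cite{AK} for $\EE_1$-forms, and Lemma \ref{lem:poly} is in \cite[\S2.5]{HW}. We give proofs that apply to all the quotients considered here. The relation between the coaction and the right unit of $\MU_\ast\MU$ is taken from \cite{Lee}.
\end{remark}

\begin{remark}
Several other ingredients have precedents. Applying $\THH$ to a Whitehead tower goes back at least to \cite{AKS}; see also \cite{LL}. The depth argument is the acyclicity lemma of Peskine and Szpiro \cite{PS}, used in the standard way to resolve exterior powers. Rognes \cite{Rog} described the circle action on $\THH_\ast(\MU)$ by means of the logarithm, and Lemma \ref{lem:bott} restates Adams's formula for the Bott map. Witt vector group schemes are related to $\THH(\BPn)$ in work of Devalapurkar \cite{Dev}, following Drinfeld and Bhatt--Lurie.
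\end{remark}

\subsection{Main Results}\label{ssec:main}
Fix a prime $p$, which may be $2$, and localize everything at $p$. Write $L=\MU_\ast$, and let
\[
\ell(z)=\sum_{k\geq0}m_kz^{k+1},\qquad m_k\in L\otimes\QQ,
\]
be the logarithm of the universal formal group law. Put $\ell_k=m_{p^k-1}$. The Hazewinkel generators $v_k\in L$ are defined by
\begin{equation}\label{eq:haz}
p\ell_k=\sum_{i=0}^{k-1}\ell_iv_{k-i}^{p^i}.
\end{equation}

\begin{definition}\label{def:versal}
An $\EE_1$-$\MU$-algebra $R$ is a \emph{versal quotient of rank $n\geq1$} if the following hold.
\begin{enumerate}
\item The map $L\to R_\ast$ is surjective, and $R_\ast$ is a polynomial $\Zp$-algebra on $n$ generators of positive degree. We write $\mm=(p,R_{>0})$.
\item Let $\pp\neq\mm$ be a prime ideal of $R_\ast$ containing $p$. Then the formal group law has finite height $h$ over the residue field $\kappa(\pp)$, and $dv_1,\dots,dv_h$ are linearly independent in $\Omega^1_{R_\ast}\otimes\kappa(\pp)$.
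\end{enumerate}
By surjectivity, the generators of $R_\ast$ have distinct even degrees. We write these degrees as $2\nu$ with $\nu\in D$.
\end{definition}

An $\MU$-algebra $R$ is a \emph{form of $\BPn$} if $\Zp[v_1,\dots,v_n]\to R_\ast$ is an isomorphism. Every form is a versal quotient, with $D=\{p-1,\dots,p^n-1\}$. There are $\EE_3$-$\MU$-algebra forms for all $p$ and $n$ \cite[Thm.~A]{HW}, and $\mathrm{tmf}_1(3)$ is one for $p=n=2$ \cite[Thm.~1.7]{Sen}. The $\EE_\infty$-$\MU$-algebra $\ku$ \cite{Joa} is a versal quotient with $D=\{1\}$, because $v_1=\beta^{p-1}$.

For $0\leq s\leq n$, define
\[
F_s:=\sum_{k_1,\dots,k_s\geq1}R_\ast\cdot dm_{k_1}\wedge\dots\wedge dm_{k_s}\ \subseteq\ \Omega^s_{R_\ast\otimes\QQ},
\]
graded so that $|dm_k|=2k$. In particular $F_0=R_\ast$.

\begin{theorem}\label{thm:main}
Let $R$ be a versal quotient of rank $n$, and let $T$ be the torsion subgroup of $\THH_\ast(R)$. There is an isomorphism of $L$-modules
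\[
\THH_\ast(R)\cong R_\ast\oplus\Sigma F_1\oplus\Sigma^2F_2\oplus\dots\oplus\Sigma^nF_n\oplus T .
\]
The module $T$ is finite in each degree and is concentrated in degrees congruent to $n+1$ modulo $2$. Its order is given by
\begin{equation}\label{eq:order}
\sum_t\log_p|T_{2t-n-1}|\,u^t=\sum_{\substack{k\geq1\\p^k-1\notin D}}\frac{u^{p^k}}{1-u^{p^k}}\prod_{\nu\in D}\frac{u^{\nu+1}-u^{p^k}}{1-u^\nu}.
\end{equation}
\end{theorem}

For example, the $2$-torsion of $\THH_\ast(\mathrm{tmf}_1(3))$ starts in degree $25$, and in degrees $25,27,\dots,39$ it has orders $2,2,2,4,2,2,2,1$.

We next describe $T$ as a module when $R$ is an $\EE_3$-$\MU$-algebra form of $\BPn$. Let $\varphi$ be the endomorphism of $R_\ast=\Zp[v_1,\dots,v_n]$ that raises each of these $n$ generators to its $p$-th power. For $j\geq0$, put
\begin{equation}\label{eq:omega}
\omega_j:=d\ell_{j+1}-\sum_{i=1}^jp^{i-1}v_i^{p^{j+1-i}}\,d\ell_{j+1-i}\ \in\ \Omega^1_{R_\ast\otimes\QQ}.
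\end{equation}
Choose elements $c_{k,j}\in R_\ast$ of degree $2p^{n+k+1}-2p^{j+1}$, for $k\geq0$ and $0\leq j\leq n+k$, such that
\begin{equation}\label{eq:c}
c_{0,n}=p,\qquad\sum_jc_{k,j}\,\omega_j=0,\qquad c_{k,j}\equiv\varphi(c_{k-1,j-1})\pmod{p^k}\quad(k\geq1).
\end{equation}
We read $c_{k,j}$ as zero outside the stated range. Given row $k-1$, finding row $k$ is a finite linear problem over $\Zp$.

Write $\gh_k(X)=\sum_{i\leq k}p^iX_i^{p^{k-i}}$ for the ghost polynomials. Define power series $f_0,f_1,\dots$ in variables $q_0,q_1,\dots$ by
\begin{equation}\label{eq:f}
\gh_j(f)=\sum_{k\geq0}p^{j-k}c_{k,j}\gh_k(q).
\end{equation}
The \emph{size} of a monomial $\prod q_k^{i_k}$ is $\sum i_kp^k$. Let $q^{[m]}$ be the monomial of size $m$ whose exponents are the base $p$ digits of $m$.

\begin{theorem}\label{thm:torsion}
Let $R$ be an $\EE_3$-$\MU$-algebra form of $\BPn$ with $n\geq1$.
\begin{enumerate}
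\item The system \eqref{eq:c} has a solution, and every solution of its first $k$ rows extends to the next row.
\item For any solution, the $f_j$ have coefficients in $R_\ast$, and the ring
\[
S_k:=R_\ast[q_0,q_1,\dots]/(\text{monomials of size}>k,\ f_{n+1},f_{n+2},\dots)
\]
is a free $R_\ast$-module with basis $q^{[0]},\dots,q^{[k]}$.
\item Let $r_{i,m,k}\in R_\ast$ be the coefficient of $q^{[k]}$ in $f_iq^{[m]}\in S_k$. Then $T$ is the $R_\ast$-module with generators $h_0,h_1,\dots$ of degrees
\[
|h_m|=2mp^{n+1}+\sum_{i=1}^{n+1}(2p^i-1)
\]
and relations
\[
\sum_{m=0}^{k-1}r_{i,m,k}\,h_m=0\qquad(0\leq i\leq n,\ k\geq1).
\]
The $h_m$ form a minimal set of generators.
\end{enumerate}
\end{theorem}

Each relation is the result of a finite computation with the formal group law. Unlike the relations in \cite{AHL} and \cite{Lee}, they are not given in closed form.

\begin{example}
Suppose that $n=1$ and that $v_i$ maps to zero for $i\geq2$, as it does for $\ku$ at $p=2$. Then $\omega_j=p^{-j-1}v_1^{p+\dots+p^j}dv_1$. We may take $c_{k,k+1}=p$ and $c_{k,k}=-v_1^{p^{k+1}}$, with all other entries zero. In Witt vector notation, $f=pV(q)-[v_1^p]q$.
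\end{example}

Both theorems rest on the following result. Its assertion about $\THH(\MU)$, for $\EE_3$-$\MU$-algebra forms of $\BPn$, is Lee's conjecture.

\begin{theorem}\label{thm:ss}
Let $R$ be a versal quotient of rank $n$. The descent spectral sequence for $\THH(R)\to\THH(R/\MU)$ has
\[
E_2^{s,\ast}\cong\begin{cases}\Sigma^{2s}F_s&0\leq s\leq n,\\ \Sigma^{n+1}T&s=n+1,\\0&s>n+1.\end{cases}
\]
The map $E_2^{s,\ast}(\THH(\MU))\to E_2^{s,\ast}(\THH(R))$ is surjective for $0\leq s\leq n$, and $E_2=E_\infty$.
\end{theorem}

We also describe the products in $\THH_\ast(R)$; see Corollary \ref{cor:ring}.

\subsection{Outline}
Section \ref{sec:prelim} constructs a weight filtration on relative $\THH$. In Section \ref{sec:dss} we show that its graded pieces on the $E_1$-page are Koszul complexes, and we prove the vanishing line. Section \ref{sec:weight} computes with these Koszul complexes and proves Theorems \ref{thm:main} and \ref{thm:ss}. In Section \ref{sec:torsion} we identify $\THH_\ast(R/\MU)$ with a subring of $R_\ast(BSU)$ and prove Theorem \ref{thm:torsion}. Section \ref{sec:integral} returns to $\ku$ over $\mathbb Z$.

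\subsection{Notations and Conventions}
\begin{itemize}
\item Everything is $p$-local except in Section \ref{sec:integral}. K\"ahler differentials are taken over $\Zp$.
\item $\Div^w$ and $\Lambda^w$ are divided and exterior powers, and $\Div=\bigoplus_w\Div^w$.
\item $\Ext_\Gamma(A)$ is the cohomology of the cobar complex of a right $\Gamma$-comodule $A$. Complexes are cohomologically graded, and $\Sigma$ shifts the internal degree.
\item We use the following facts about $L$ \cite[\S3.1, A2]{Rav}. It has one polynomial generator in each degree $2k>0$. Modulo decomposables of $L\otimes\QQ$, such a generator is a unit multiple of $pm_k$ if $k+1$ is a power of $p$, and a unit multiple of $m_k$ otherwise. Moreover $(k+1)m_k\in L$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Topological Hochschild Homology}
Let $S$ be an $\EE_\infty$-ring, $R$ an $\EE_1$-$S$-algebra, and $M$ a module over $R\otimes_SR^{op}$. We write
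\[
\THH(R/S;M)=M\otimes_{R\otimes_SR^{op}}R\simeq\THH(R;M)\otimes_{\THH(S)}S,
\]
and omit $M$ when $M=R$. If $R$ is an $\EE_k$-$S$-algebra, then $\THH(R/S)$ is an $\EE_{k-1}$-$S$-algebra. If $R$ is an $\EE_\infty$-$S$-algebra, the pinch map of the circle gives $\THH(R/S)$ a coproduct over $R$.

\begin{proposition}\label{prop:weight}
Suppose that $S$ and $M$ are connective with homotopy in even degrees, and that $R_\ast=S_\ast/I$ for an ideal $I$ generated by a regular sequence. Then $\THH_\ast(R/S;M)$ is concentrated in even degrees. It has an increasing filtration $0=\Fil_{-1}\subseteq\Fil_0\subseteq\cdots$, finite in each degree, with
\[
\gr_w\THH_\ast(R/S;M)\cong M_\ast\otimes_{R_\ast}\Div^w_{R_\ast}(\Sigma^2I/I^2).
\]
The filtration and the isomorphism are natural in $(S,R,M)$. They respect products and coproducts when these are defined.
\end{proposition}

We call this the \emph{weight filtration}.

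\begin{proof}
The Whitehead tower is lax symmetric monoidal, so we can form $\THH(\tau_{\geq\ast}R/\tau_{\geq\ast}S;\tau_{\geq\ast}M)$ in filtered spectra. Its underlying spectrum is $\THH(R/S;M)$, and its $j$-th stage is $j$-connective. The associated graded objects of the three towers lie in the heart of the diagonal $t$-structure on graded spectra. Their multiplicative structures are therefore those of the ordinary graded rings $S_\ast,R_\ast$ and the bimodule $M_\ast$. This bimodule is symmetric, since $S_\ast\to R_\ast$ is surjective. We obtain a convergent spectral sequence starting from the derived Hochschild homology $\HH_\ast(R_\ast/S_\ast;M_\ast)$.

The cotangent complex of $S_\ast\to R_\ast$ is the free module $I/I^2$ in homological degree $1$. The Hochschild--Kostant--Rosenberg filtration \cite[\S2.2]{BMS} then gives natural isomorphisms $\HH_{2w}=M_\ast\otimes\Div^w(I/I^2)$ and $\HH_{2w+1}=0$. So the spectral sequence lies in even total degrees and collapses. Products and coproducts are defined on the filtered objects, and on Hochschild homology they are those of the divided power algebra.
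\end{proof}

\subsection{Suspension Elements}
For a map $S\to R$ of $\EE_\infty$-rings, let $\sigma$ be the $S$-linear map
\[
\Sigma\fib(S\to R)\to R\sqcup_SR\to R\otimes_SR
\]
of \cite[\S2.2]{Lee}; the middle term is a pushout of spectra. In the situation of Proposition \ref{prop:weight}, applying it twice gives a map $\sigma^2:\Sigma^2I/I^2\to\THH_\ast(R/S)$. The same construction can be made in filtered spectra, where on graded pieces it is the usual isomorphism $I/I^2\cong\HH_2$. Hence $\sigma^2$ identifies $\gr_1$ with the kernel of the augmentation on $\Fil_1$.

Let $J=\ker(\MU_\ast\MU\to L)$, with its usual generators $b_1,b_2,\dots$. The derivation $x\mapsto\eta_Rx-\eta_Lx$ gives a map $\Omega^1_L\to J/J^2$, which is a rational isomorphism. We use it to regard $J/J^2$ as a submodule of $\Omega^1_{L\otimes\QQ}$. Reducing the identity $(\eta_R\ell)(z+\sum b_kz^{k+1})=(\eta_L\ell)(z)$ modulo $J^2$ gives
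\begin{equation}\label{eq:db}
\sum_{k\geq1}dm_k\,z^{k+1}=-\ell'(z)\sum_{k\geq1}b_kz^{k+1}.
\end{equation}
Since $\ell'(z)$ is a unit of $L[[z]]$, the elements $dm_1,dm_2,\dots$ form an $L$-basis of $J/J^2$.

Put
\[
\Gamma:=\THH_\ast(\MU/\MU\otimes\MU)=\pi_\ast(\MU\otimes_{\THH(\MU)}\MU).
\]
The Thom isomorphism $\MU\otimes\MU\simeq\MU\otimes BU_+$ is an equivalence of augmented $\EE_\infty$-$\MU$-algebras. Taking bar constructions once and twice, and using Bott periodicity, we get
\[
\THH_\ast(\MU)=\MU_\ast(SU)=\Lambda_L(\sigma b_1,\sigma b_2,\dots),\qquad\Gamma=\MU_\ast(BSU).
\]
The elements $\sigma^2\alpha$, for $\alpha\in J/J^2$, are primitive. Up to an overall sign, $\sigma^2$ is induced by the Bott map $\Sigma^2BU\to BSU$.

Regard $\Gamma$ as a subring of $\MU_\ast(BU)=L[\beta_1,\beta_2,\dots]$. It is a direct summand as an $L$-module. Put $\beta(z)=1+\sum\beta_kz^k$, and define the Newton classes $\zeta_k$ by $z\beta'(z)/\beta(z)=\sum_{k\geq1}\zeta_kz^k$.

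\begin{lemma}\label{lem:bott}
We have $\sigma^2dm_{k-1}=\pm(\zeta_k-km_{k-1}\zeta_1)$, with a sign independent of $k$.
\end{lemma}
\begin{proof}
Compare \cite[Prop.~II.12.6]{Ada}. The Thom isomorphism takes $b_k$ to $\beta_k$. On $\mathbb{CP}^1\times\mathbb{CP}^\infty$, the Bott map classifies $(\mathcal L_1-1)(\mathcal L_2-1)$, where $\mathcal L_1,\mathcal L_2$ are the two universal line bundles. Its effect on homology is thus given by the series $\beta(y+_{\MU}z)/(\beta(y)\beta(z))$ modulo $y^2$. The coefficient of $y$ is
\[
\pm\sum_{k\geq1}\sigma^2b_k\,z^k=\frac{\beta'(z)}{\beta(z)\ell'(z)}-\beta_1 .
\]
Multiply by $z\ell'(z)$ and apply \eqref{eq:db}.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $R$ be an $\EE_1$-$\MU$-algebra, and suppose that $x\in L$ maps to zero in $R_\ast$. Then $x$ and $\sigma dx$ map to zero under $\THH_\ast(\MU)\to\THH_\ast(R)$.
\end{lemma}
\begin{proof}
The circle action gives a map $S^1_+\otimes R\to\THH(R)$, natural in the $\EE_1$-ring $R$. For $\MU$ it is the composite
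\[
\MU\sqcup_{\MU\oplus\MU}\MU\to\MU\sqcup_{\MU\otimes\MU}\MU\to\THH(\MU).
\]
The class $\eta_Rx-\eta_Lx$ is the image of $(-x,x)\in\pi_\ast\fib(\MU\oplus\MU\to\MU)$. Thus $x$ and $\sigma dx$ are the images of $1\otimes x$ and $[S^1]\otimes x$ in $\pi_\ast(S^1_+\otimes\MU)$. Both classes vanish in $\pi_\ast(S^1_+\otimes R)$.
\end{proof}

\subsection{Koszul Complexes}
Let $\delta:P\to Q$ be a map of evenly graded free modules over a commutative ring. It makes $\Div(P)$ a comodule over $\Div(Q)$. Define a complex in degrees $0,\dots,w$ by
\[
K_w(\delta)=\bigl(\Div^wP\to\Div^{w-1}P\otimes Q\to\dots\to P\otimes\Lambda^{w-1}Q\to\Lambda^wQ\bigr).
\]
The differential on $K(\delta)=\bigoplus_wK_w(\delta)$ is the derivation with $\gamma_j(x)\mapsto\gamma_{j-1}(x)\otimes\delta x$.

\begin{lemma}\label{lem:koszul}\leavevmode
\begin{enumerate}
\item We have $K(\delta\oplus\delta')=K(\delta)\otimes K(\delta')$ and $H^w(K_w(\delta))=\Lambda^w\coker\delta$.
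\item If $\delta$ is injective with free cokernel, then $H^s(K_w(\delta))=0$ for $s\neq w$.
\item The weight $w$ part of the cobar complex of $\Div(P)$ over $\Div(Q)$ is naturally quasi-isomorphic to $K_w(\delta)$. The cycle $1\otimes\alpha_1\otimes\dots\otimes\alpha_w$, with $\alpha_i\in Q$, corresponds to $\pm\alpha_1\wedge\dots\wedge\alpha_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the definition. The Koszul complex of the identity of a free module of rank one is contractible in positive weights. By (a) the same holds for every isomorphism, which gives (b). In particular $K(\mathrm{id}_Q)$ is a split resolution of the ground ring by cofree $\Div(Q)$-comodules. The cobar resolution maps to it by projecting each bar factor to $Q$ and taking exterior products. This map is a homotopy equivalence of complexes of comodules. Cotensoring it with $\Div(P)$ gives (c).
\end{proof}

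\section{Descent Spectral Sequence}\label{sec:dss}

From now on $R$ is a versal quotient of rank $n$, and $I=\ker(L\to R_\ast)$. Choose polynomial generators $x_k\in L_{2k}$. Those with $k\in D$ map to polynomial generators of $R_\ast$. After subtracting polynomials in these from the others, we have $I=(x_k:k\notin D)$. Put
\[
P=\Sigma^2I/I^2,\qquad Q=R_\ast\otimes_L\Sigma^2J/J^2,\qquad\delta:P\to Q,\quad\delta x=dx,\qquad U=\coker\delta .
\]
The $R_\ast$-modules $P$ and $Q$ are free, on the $x_k$ with $k\notin D$ and on all the $dm_k$ respectively. We write $K_w=K_w(\delta)$.

\subsection{The Cobar Complex}
Let $M$ be $R$, $\Zp$, or $\Fp$, viewed as a module over $R\otimes_{\MU}R^{op}$. Tensor $\THH(R;M)$ with the descent diagram of $\THH(\MU)\to\MU$. By base change, the result is the cosimplicial spectrum
\[
\THH(R/\MU^{\otimes(\bullet+1)};M),
\]
where $\MU^{\otimes(s+1)}$ acts through its multiplication map. Its homotopy groups form the cobar complex
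\[
C^s(M)=\THH_\ast(R/\MU;M)\otimes_L\Gamma^{\otimes_Ls},
\]
and the coaction $\psi$ is induced by $\eta_R:\MU\to\MU\otimes\MU$; see \cite[\S3]{Lee}. We write
\[
A=\THH_\ast(R/\MU),\qquad C=C(R).
\]
The fiber of $\THH(\MU)\to\MU$ is $3$-connective, so the \emph{descent spectral sequence}
\[
E_2^{s,t}=H^s(C)_t=\Ext_\Gamma^{s,t}(A)\Longrightarrow\THH_{t-s}(R)
\]
converges strongly. It is a module over the corresponding spectral sequence for $\MU$. In the latter, $\sigma^2\alpha$ is a permanent cycle detecting $\sigma\alpha$, for $\alpha\in J/J^2$ \cite[\S3.2]{Lee}. Hence
\begin{equation}\label{eq:cycle}
1\otimes\sigma^2\alpha_1\otimes\dots\otimes\sigma^2\alpha_s\in C^s
\end{equation}
is a permanent cycle. Up to sign it represents the image of $\sigma\alpha_1\cdots\sigma\alpha_s$, a class of descent filtration at least $s$.

\begin{proposition}\label{prop:gr}
The weight filtration is a filtration of $C$ by subcomplexes, and $\gr_wC$ is quasi-isomorphic to $K_w$.
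\end{proposition}
\begin{proof}
The kernel of $\pi_\ast\MU^{\otimes(s+1)}\to R_\ast$ is generated by a regular sequence, consisting of the $x_k$ with $k\notin D$ and $s$ copies of the $b_k$. Its conormal module, shifted by $2$, is $P\oplus Q^{\oplus s}$. By Proposition \ref{prop:weight},
\[
\gr C^s=\Div(P)\otimes_{R_\ast}\Div(Q)^{\otimes s},
\]
and the cofaces are induced by the maps of conormal modules. The right unit induces $x\mapsto(x,\delta x)$, and the coproduct of $\MU_\ast\MU$ induces the diagonal of $Q$. So $\gr C$ is the cobar complex of Lemma \ref{lem:koszul}(c).
\end{proof}

\subsection{The Vanishing Line}
Put
\[
\bar A=\THH_\ast(R/\MU;\Fp),\qquad B=\THH_\ast(\Fp/\MU),\qquad\bar\Gamma=\Fp\otimes_L\Gamma=H_\ast(BSU;\Fp).
\]
Both $B$ and $\bar\Gamma$ are connected commutative Hopf algebras over $\Fp$, and $\bar\Gamma$ is a polynomial ring.

\begin{lemma}\label{lem:B}\leavevmode
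\begin{enumerate}
\item The coaction of $\bar\Gamma$ on $B$ is $(1\otimes\rho)\Delta$ for a surjective map of Hopf algebras $\rho:B\to\bar\Gamma$. The ring $B$ is an integral domain, and it is a cofree $\bar\Gamma$-comodule.
\item The map $\bar A\to B$ induced by $R\to\Fp$ is injective, and its image is a subcoalgebra. On weight graded pieces it is an inclusion $\Div(V')\subseteq\Div(V)$, where $V'\subseteq V$ is a subspace of codimension $n+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The coaction $\psi:B\to\THH_\ast(\Fp/\MU\otimes\MU)=B\otimes\bar\Gamma$ is a map of Hopf algebras, by naturality of the pinch coproduct. Its projection to $B$ is the identity. Let $\rho$ be its projection to $\bar\Gamma$. A coalgebra map into a tensor product is determined by its two projections, so $\psi=(1\otimes\rho)\Delta$.

The map $\rho$ is obtained by applying $-\otimes_{\THH(\MU)}\MU$ to the augmentation $\THH(\Fp)\to\Fp$. By B\"okstedt's theorem $\THH_\ast(\Fp)=\Fp[\mu]$ with $|\mu|=2$, so $\Fp$ is the cofiber of $\mu$. As $B$ and $\bar\Gamma$ are even, we obtain an exact sequence
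\[
0\to\Sigma^2B\xrightarrow{\mu}B\xrightarrow{\rho}\bar\Gamma\to0 .
\]
Thus $B$ is polynomial on $\mu$ and on lifts of the generators of $\bar\Gamma$. Surjectivity of $\rho$ implies cofreeness by \cite[Thm.~4.7]{MM}.

(b) By Proposition \ref{prop:weight}, the associated graded map has the stated form. Here $V$ has a basis given by $p$ and all the $x_k$, and $V'$ is spanned by the $x_k$ with $k\notin D$. In particular the map is injective. Base change of the cyclic bar construction identifies $\THH(R/\MU;\Fp)$ with the bar construction of the augmented $\EE_1$-$\Fp$-algebra $\Fp\otimes_{\MU}R$, naturally in $R$. Hence $\bar A\to B$ is a map of coalgebras.
\end{proof}

\begin{proposition}\label{prop:vanishing}
We have $H^s(C)=0$ for $s>n+1$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:B}(b), $\bar A$ is a filtered $B$-comodule. By Lemma \ref{lem:koszul}, the associated graded of its cobar complex over $B$ has cohomology $\Lambda^s(V/V')$ in degree $s$. So $\Ext^s_B(\bar A)=0$ for $s>n+1$. Since $B$ is connected, the minimal resolution of $\bar A$ by cofree $B$-comodules has length at most $n+1$. By Lemma \ref{lem:B}(a), it is also a resolution by cofree $\bar\Gamma$-comodules. Therefore $H^s(C(\Fp))=0$ for $s>n+1$.

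By evenness, the sequence $0\to C(\Zp)\xrightarrow{p}C(\Zp)\to C(\Fp)\to0$ is exact. So $H^s(C(\Zp))$ is $p$-divisible for $s>n+1$. It is finitely generated over $\Zp$ in each degree, and hence zero. Finally, by evenness again, the Whitehead tower of the bimodule $R$ induces a filtration of $C$. This filtration is finite in each degree, and its quotients are finite sums of shifts of $C(\Zp)$.
\end{proof}

\section{Weight Filtration}\label{sec:weight}

\subsection{Acyclicity}
Condition (b) of Definition \ref{def:versal} enters through the next lemma.

\begin{lemma}\label{lem:fiber}
For every prime ideal $\pp\neq\mm$ of $R_\ast$, the map $\delta\otimes\kappa(\pp)$ is injective.
\end{lemma}
\begin{proof}
Write $\kappa=\kappa(\pp)$. Up to a shift, the map is the composite
\[
I/I^2\otimes\kappa\to\Omega^1_L\otimes\kappa\to J/J^2\otimes\kappa .
\]
The first arrow is injective with cokernel $\Omega^1_{R_\ast}\otimes\kappa$. If $p\notin\pp$, the second is an isomorphism. Suppose that $p\in\pp$, and let $h$ be the height over $\kappa$. By Definition \ref{def:versal}(b), it suffices to show that the kernel of the second arrow is spanned by $dv_1,\dots,dv_h$.

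Differentiating \eqref{eq:haz} gives
\begin{equation}\label{eq:theta}
\theta_k:=dv_k+\sum_{i=1}^{k-1}(p^i\ell_i)v_{k-i}^{p^i-1}\,dv_{k-i}=p\,d\ell_k-\sum_{i=1}^{k-1}v_{k-i}^{p^i}\,d\ell_i .
\end{equation}
Since $p^i\ell_i\in L$, the $\theta_k$ and the $dv_k$ are related by a unitriangular matrix over $L$. So the $\theta_k$, together with the $dx_j$ for which $j+1$ is not a power of $p$, form a basis of $\Omega^1_L$.

In $\kappa$ we have $p=v_1=\dots=v_{h-1}=0$ and $v_h\neq0$. Hence $\theta_1,\dots,\theta_h$ map to zero. Order the basis $dm_1,dm_2,\dots$ of the target by degree. For $k>h$, the image of $\theta_k$ has leading term $-v_h^{p^{k-h}}d\ell_{k-h}$. The image of $dx_j$ has leading term a unit times $dm_j$. These leading terms involve distinct basis elements, so the images are linearly independent. The kernel is therefore spanned by $\theta_1,\dots,\theta_h$, as required.
\end{proof}

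\begin{proposition}\label{prop:acyclic}\leavevmode
\begin{enumerate}
\item We have $H^s(K_w)=0$ for $s<\min(w,n+1)$.
\item For $w\leq n$, the module $H^w(K_w)=\Lambda^wU$ has no $p$-torsion, and it is isomorphic to $\Sigma^{2w}F_w$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\delta$ is the union of maps $\delta_{\leq k}$ between finitely generated free modules, obtained by keeping the basis elements of index at most $k$. Let $\pp\neq\mm$. By Lemma \ref{lem:fiber}, each $(\delta_{\leq k})_\pp$ is injective with free cokernel. Apply Lemma \ref{lem:koszul} and pass to the colimit. We find that $H^s(K_w)_\pp=0$ for $s<w$, and that $(\Lambda^wU)_\pp$ is flat over $(R_\ast)_\pp$. So $H^s(K_w)$ for $s<w$, and the $p$-torsion of $\Lambda^wU$, are $\mm$-power torsion modules.

The ideal $\mm$ is generated by a regular sequence of length $n+1$. The local cohomology $H^\ast_\mm$ of a free module is therefore concentrated in degree $n+1$. As $K_w$ is a bounded complex of free modules in nonnegative degrees, its local hypercohomology $\mathbb H^i_\mm(K_w)$ vanishes for $i\leq n$. On the other hand, if $K_w$ has no cohomology below degree $s$, then
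\[
\mathbb H^s_\mm(K_w)=H^0_\mm(H^s(K_w)).
\]
Part (a) follows by induction on $s$. For $s=w\leq n$ we get $H^0_\mm(\Lambda^wU)=0$, so $\Lambda^wU$ has no $p$-torsion. It therefore embeds in its rationalization, which is $\Sigma^{2w}\Omega^w_{R_\ast\otimes\QQ}$. The image is $\Sigma^{2w}F_w$, because the $dm_k$ generate $U$.
\end{proof}

\begin{proposition}\label{prop:low}
There is a map $\Lambda^sU\to H^s(C)$ taking $\alpha_1\wedge\dots\wedge\alpha_s$ to the class of \eqref{eq:cycle}. It is bijective for $s\leq n$ and injective for $s=n+1$. The complex $C/\Fil_nC$ has cohomology only in degree $n+1$, where it agrees with that of $C$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:gr}, $\Fil_{s-1}C$ has no cohomology in degrees $\geq s$. Hence $H^s(\Fil_sC)=H^s(K_s)=\Lambda^sU$, which defines the map. By Proposition \ref{prop:acyclic}(a), $C/\Fil_sC$ has no cohomology in degrees $\leq\min(s,n)$. The long exact sequence gives the claims about bijectivity and injectivity. Since $\Fil_nC$ has no cohomology above degree $n$, the complexes $C$ and $C/\Fil_nC$ have the same cohomology there. The last claim now follows from Proposition \ref{prop:vanishing}.
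\end{proof}

\subsection{The Order of the Top Row}

\begin{proposition}\label{prop:order}
Each group $H^{n+1}(C)_{2t}$ is finite, and $\sum_t\log_p|H^{n+1}(C)_{2t}|\,u^t$ equals the right-hand side of \eqref{eq:order}.
\end{proposition}
\begin{proof}
For a complex $X$ with finite total cohomology in each internal degree, put
\[
\chi(X)=\sum_{s,t}(-1)^s\log_p|H^s(X)_{2t}|\,u^t .
\]
This is additive in short exact sequences. Let $\delta_0=\delta\otimes_{R_\ast}\Zp$. The subcomplexes $R_{\geq j}K_w$ filter $K_w$ with quotients $R_j\otimes K_w(\delta_0)$. We shall see that $K_w(\delta_0)$ has finite cohomology in each degree when $w>n$. Granting this, so does $C/\Fil_nC$, and
\begin{equation}\label{eq:chi}
\chi(C/\Fil_nC)=\prod_{\nu\in D}\frac1{1-u^\nu}\cdot\sum_{w>n}\chi(K_w(\delta_0)).
\end{equation}

The map $\delta_0$ is diagonal: $\delta_0x_i=\varepsilon_i\,dm_i$, where $\varepsilon_i$ has valuation $1$ if $i+1$ is a power of $p$ and is a unit otherwise. Therefore
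\[
K(\delta_0)=\Lambda(dm_\nu:\nu\in D)\otimes\bigotimes_{i\notin D}\Bigl(\Zp\oplus\bigoplus_{j\geq1}M_{i,j}\Bigr).
\]
Here $M_{i,j}=(\Zp\xrightarrow{\varepsilon_i}\Zp)$ lies in cohomological degrees $0$ and $1$, weight $j$, and internal degree $2j(i+1)$. The class $dm_\nu$ has cohomological degree $1$, weight $1$, and internal degree $2\nu+2$.

Expand the tensor product. Since $|D|=n$, a summand of weight greater than $n$ has at least one factor $M_{i,j}$, and so it has finite cohomology. A summand with two or more such factors is the fiber of an endomorphism of a complex with finite cohomology, and so it has $\chi=0$. A summand with exactly one such factor contributes only if $i=p^k-1$. Summing over the $k\geq1$ with $p^k-1\notin D$, we get
\begin{align*}
\sum_{w>n}\chi(K_w(\delta_0))&=-\sum_k\sum_{E\subseteq D}(-1)^{|E|}\prod_{\nu\in E}u^{\nu+1}\sum_{j\geq n+1-|E|}u^{jp^k}\\
&=(-1)^{n+1}\sum_k\frac{u^{p^k}}{1-u^{p^k}}\prod_{\nu\in D}\bigl(u^{\nu+1}-u^{p^k}\bigr).
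\end{align*}
Combine this with \eqref{eq:chi} and the last claim of Proposition \ref{prop:low}.
\end{proof}

\subsection{Extension Problems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ss}]
Let $s\leq n$. By Propositions \ref{prop:acyclic} and \ref{prop:low}, $E_2^{s,\ast}\cong\Sigma^{2s}F_s$, and this module is generated over $L$ by the classes \eqref{eq:cycle}. These come from $\THH(\MU)$ and are permanent cycles. By Proposition \ref{prop:vanishing}, the rows above $n+1$ vanish. So every differential after $d_1$ is zero.

The map $\THH_\ast(\MU)\to\THH_\ast(R)$ is $\THH_\ast(\MU)$-linear. By Lemma \ref{lem:kill}, it annihilates the ideal generated by $x$ and $\sigma dx$ for $x\in I$. It therefore factors through an $L$-linear map
\begin{equation}\label{eq:Psi}
\Psi:\bigoplus_{s\geq0}\Sigma^{-s}\Lambda^sU\to\THH_\ast(R).
\end{equation}
The $s$-th summand lands in descent filtration $s$. For $s\leq n$ it maps isomorphically onto $E_\infty^{s,\ast}$. Hence the restriction of $\Psi$ to $\bigoplus_{s\leq n}\Sigma^sF_s$ is injective, and its image is a complement to the submodule of descent filtration $n+1$.

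That submodule is $\Sigma^{-n-1}E_2^{n+1,\ast}$, which is finite in each degree by Proposition \ref{prop:order}. Its complement is torsion-free, so it equals $T$. The parity statement holds because $C$ lies in even internal degrees, and \eqref{eq:order} is Proposition \ref{prop:order}.
\end{proof}

\begin{corollary}\label{cor:ring}
Suppose that $R$ is moreover an $\EE_2$-$\MU$-algebra. Then $\Psi$ is a map of $R_\ast$-algebras. It embeds $\Sigma^{n+1}\Lambda^{n+1}F_1$ in $T$ and annihilates the higher exterior powers. The ideal $T$ is annihilated by $T$ and by $\Sigma^sF_s$ for $s\geq1$.
\end{corollary}
\begin{proof}
In this case $\THH(R)$ is a $\THH(\MU)$-algebra, and the descent filtration is multiplicative. Filtration $n+2$ is zero. The injectivity is the case $s=n+1$ of Proposition \ref{prop:low}.
\end{proof}

\section{Torsion via Witt Vectors}\label{sec:torsion}

In this section the versal quotient $R$ is an $\EE_3$-$\MU$-algebra. Then $A$ is a commutative $R_\ast$-algebra, and it is a comodule algebra over $\Gamma_R:=R_\ast\otimes_L\Gamma=R_\ast(BSU)$. We regard $Q$ as a submodule of $\Gamma_R$ by means of $\sigma^2$. We regard $P$ as a submodule of $Q$ by means of $\delta$.

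\subsection{The Comodule}

\begin{lemma}\label{lem:poly}
The $R_\ast$-algebra $A$ is polynomial.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:weight}, $A$ is a free $R_\ast$-module and $A/\mm A=\bar A$. The map $A\to B$ is a ring map. By Lemma \ref{lem:B}, $\bar A$ is then a Hopf subalgebra of the integral domain $B$. Borel's structure theorem \cite[Thm.~7.11]{MM} shows that $\bar A$ is polynomial. Homogeneous lifts of its generators are polynomial generators of $A$, by Nakayama's lemma.
\end{proof}

\begin{proposition}\label{prop:saturation}
There is an injective map of filtered comodule algebras $A\to\Gamma_R$ that induces $\Div(\delta)$ on associated gradeds. Its image is
\[
\Gamma_R\cap(R_\ast\otimes\QQ)[P],
\]
where the intersection is taken in $\Gamma_R\otimes\QQ$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:poly}, we may choose a map of graded $R_\ast$-algebras $\epsilon:A\to R_\ast$. Then $\iota=(\epsilon\otimes1)\psi$ is a map of filtered comodule algebras, and $\gr\iota=\Div(\delta)$. It takes $\Fil_1A\cap\ker\epsilon$ into the augmentation ideal of $\Gamma_R$, and hence onto $P\subseteq Q$. Since $\Fil_1A$ generates $A$ rationally, $\iota(A)\otimes\QQ=(R_\ast\otimes\QQ)[P]$.

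As $n\geq1$, the prime ideal $(p)$ is not $\mm$. By Lemma \ref{lem:fiber}, $\Div(\delta)$ is injective over the fraction field of $R_\ast/p$. Its source is free, so it is injective modulo $p$. Hence $\iota$ is injective modulo $p$. In each degree $\iota$ is a map of finitely generated free $\Zp$-modules, so it is injective with torsion-free cokernel. This identifies the image.
\end{proof}

We identify $A$ with this subring. In particular, the complex $C$, and with it the module $T$, depends only on the formal group law of $R$. Since $U=Q/P$ is torsion-free, we also have
\begin{equation}\label{eq:AQ}
A\cap Q=P .
\end{equation}

\subsection{Witt Vector Coordinates}
For the rest of this section, $R$ is a form of $\BPn$. Let $\mathcal W=\Zp[X_0,X_1,\dots]$ be the Hopf algebra representing the additive group of $p$-typical Witt vectors. The elements $\gh_k(X)$ are primitive. We use three classical facts; see \cite{Car} and \cite[\S\S17, 37]{Haz}.
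\begin{enumerate}[label=(W\arabic*)]
\item (Dwork's lemma.) Let $H$ be a ring without $p$-torsion, and let $\varphi$ be an endomorphism of $H$ that lifts the Frobenius. A finite or infinite sequence $y_0,y_1,\dots$ in $H$ is the sequence of ghost components of a Witt vector over $H$ if and only if $y_k\equiv\varphi(y_{k-1})\pmod{p^k}$ for $k\geq1$.
\item The ring $\mathcal W$ has a Frobenius lift with $\gh_k(X)\mapsto\gh_{k+1}(X)$.
\item (Cartier duality.) The coefficients of the monomials in $Y_0,Y_1,\dots$ in the series
\[
\mathcal E(X,Y)=\exp\Bigl(\sum_{k\geq0}p^{-k}\gh_k(X)\gh_k(Y)\Bigr)
\]
form a $\Zp$-basis of $\mathcal W$. The series is group-like, so it identifies the dual algebra of $\mathcal W$ with the ring of power series in the $Y_k$.
\end{enumerate}
Filter $\mathcal W$ by degree as rational polynomials in the $\gh_k(X)$. The coefficient of $\prod Y_k^{i_k}$ in $\mathcal E$ is $\prod\gh_k(X)^{i_k}/i_k!$ plus terms of lower filtration. So $\gr\mathcal W$ is the divided power algebra on the $\gh_k(X)$.

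Let $g_j\in Q$ be given by the formula \eqref{eq:omega}, now read in $Q$, and let $Q'$ be the span of the $g_j$. It is also the span of the $d\ell_k$.

\begin{lemma}\label{lem:ghost}
The $g_j$ are the ghost components of a Witt vector $e=(e_0,e_1,\dots)$ over $\Gamma_R$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:bott} and \eqref{eq:haz}, we have
\[
\pm g_j=\zeta_{p^{j+1}}-\sum_{i=1}^{j+1}p^{i-1}v_i^{p^{j+1-i}}\zeta_{p^{j+1-i}}
\]
in $R_\ast(BU)$, with a sign independent of $j$. This ring is the ring of symmetric functions over $R_\ast$, and the $\zeta_k$ are the power sums. So $\varphi$ extends to a Frobenius lift of it with $\varphi(\zeta_k)=\zeta_{pk}$. For $j\geq1$,
\[
\pm\bigl(g_j-\varphi(g_{j-1})\bigr)=-p^jv_{j+1}\zeta_1-\sum_{i=1}^jp^{i-1}\bigl(v_i^{p^{j+1-i}}-\varphi(v_i)^{p^{j-i}}\bigr)\zeta_{p^{j+1-i}} .
\]
This is divisible by $p^j$, because $v_i^p\equiv\varphi(v_i)\pmod p$. By (W1), the $g_j$ are the ghost components of a Witt vector over $R_\ast(BU)$. Its coordinates lie in $\Gamma_R\otimes\QQ$, and so they lie in the direct summand $\Gamma_R$.
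\end{proof}

Sending $X_j$ to $e_j$ gives a map of Hopf algebras $R_\ast\otimes\mathcal W\to\Gamma_R$. It respects the filtrations, because the weight filtration is multiplicative and has torsion-free quotients. Its associated graded is the inclusion $\Div(Q')\subseteq\Div(Q)$. So it is injective, and we call its image $\Gamma'$. By (W2), $\varphi$ extends from $R_\ast$ to a Frobenius lift of $\Gamma'$ with $g_j\mapsto g_{j+1}$. We denote this lift by $\varphi'$.

For $k>n$, take $x_{p^k-1}$ to be $v_k$ minus a polynomial in $v_1,\dots,v_n$. Let $P'\subseteq P$ be the span of these elements. By \eqref{eq:theta}, $P'\subseteq Q'$. The map $P/P'\to Q/Q'$ is triangular with units on the diagonal, so it is an isomorphism. Thus
\begin{equation}\label{eq:PQ}
P+Q'=Q,\qquad P\cap Q'=P',
\end{equation}
and $\delta$ is the direct sum of the inclusion $P'\to Q'$ and an isomorphism.

Given elements $c_{k,j}$, put $\mu_k=\sum_jc_{k,j}g_j\in Q'$. Since $U$ embeds in $\Sigma^2\Omega^1_{R_\ast\otimes\QQ}$, the system \eqref{eq:c} says exactly that
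\begin{equation}\label{eq:mu}
\mu_0=\delta x_{p^{n+1}-1},\qquad\mu_k\in P',\qquad\mu_k\equiv\varphi'(\mu_{k-1})\pmod{p^kQ'} .
\end{equation}

\begin{proposition}\label{prop:lift}
Any homogeneous elements $\mu_0,\dots,\mu_{k-1}$ satisfying \eqref{eq:mu} can be extended by an element $\mu_k$. Every infinite solution $(\mu_k)$ is a basis of $P'$, and has $c_{k,n+k}\in p\Zp^\times$.
\end{proposition}
\begin{proof}
By (W1), the sequence $(\mu_0,\dots,\mu_{k-1},\varphi'(\mu_{k-1}))$ consists of the ghost components of a Witt vector $(a_0,\dots,a_{k-1},\tilde a)$ over $\Gamma'$. For $i<k$, the element $a_i$ is a rational polynomial in $\mu_0,\dots,\mu_i$. So $a_i\in A$ by Proposition \ref{prop:saturation}. All the ghost components are primitive, so the coproducts of the coordinates are given by Witt vector addition. In particular
\[
\Delta\tilde a-\tilde a\otimes1\in A\otimes\Gamma_R,
\]
and $\tilde a$ defines an element of $\Ext^0_{\Gamma_R}(\Gamma_R/A)$.

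The connecting map $\Ext^0_{\Gamma_R}(\Gamma_R/A)\to\Ext^1_{\Gamma_R}(A)=H^1(C)$ is injective, because $\Ext^0_{\Gamma_R}(\Gamma_R)=R_\ast\subseteq A$. It takes the class of $\alpha\in Q$ to the class of $\pm1\otimes\alpha$. By Proposition \ref{prop:low} with $s=1\leq n$, these classes exhaust $H^1(C)$. Hence $\tilde a\in Q+A$, which equals $Q'+A$ by \eqref{eq:PQ}. Choose a homogeneous $\alpha\in Q'$ with $\tilde a-\alpha\in A$, and put
\[
\mu_k:=\varphi'(\mu_{k-1})-p^k\alpha=p^k(\tilde a-\alpha)+\sum_{i<k}p^ia_i^{p^{k-i}} .
\]
This element lies in $Q'\cap A$, which is $P'$ by \eqref{eq:AQ} and \eqref{eq:PQ}. This proves the first claim.

An infinite solution consists of the ghost components of a Witt vector $a$ with coordinates in $A\cap\Gamma'$. So $\mu_k\equiv\mu_0^{p^k}\pmod{pA}$. The image of $\mu_0$ in the integral domain $A/\mm A$ is nonzero. Hence $\mu_k\notin\mm P'$. For degree reasons, $\mu_k$ is then a unit multiple of $\delta x_{p^{n+k+1}-1}$ plus a combination of earlier basis elements. Thus the $\mu_k$ form a basis. The last claim holds because $g_{n+k}$ has coefficient $p$ in $\delta x_{p^{n+k+1}-1}$.
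\end{proof}

Fix a solution, with its Witt vector $a$, and put $A'=R_\ast[a_0,a_1,\dots]\subseteq A\cap\Gamma'$. As for $\Gamma'$, the map $R_\ast\otimes\mathcal W\to A'$ with $X_k\mapsto a_k$ is an isomorphism of filtered algebras, and $\gr A'=\Div(P')$. The $\mu_k$ are primitive, so $A'$ is a Hopf subalgebra of $\Gamma'$.

\begin{corollary}\label{cor:typical}
The map $\Ext_{\Gamma'}(A')\to\Ext_{\Gamma_R}(A)=H^\ast(C)$ is an isomorphism.
\end{corollary}
\begin{proof}
The map of cobar complexes respects the filtrations. By Lemma \ref{lem:koszul}(c), its associated graded is equivalent to $K(P'\to Q')\to K(P\to Q)$. This is a quasi-isomorphism by parts (a) and (b) of that lemma, since $\delta$ is the sum of $P'\to Q'$ and an isomorphism.
\end{proof}

\subsection{Generators and Relations}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Part (a) is Proposition \ref{prop:lift}. We prove (b) and (c) in four steps.

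\textbf{Step 1: the dual map.} By (W3), the series $\mathcal E(e,Y)$ and $\mathcal E(a,q)$ identify the $R_\ast$-linear duals of $\Gamma'$ and $A'$ with $R_\ast[[Y_0,Y_1,\dots]]$ and $R_\ast[[q_0,q_1,\dots]]$. Here arbitrary infinite sums of monomials are allowed. The dual of the inclusion $A'\subseteq\Gamma'$ is a continuous ring map. Let $f_j\in R_\ast[[q]]$ be the image of $Y_j$. Then $\mathcal E(e,f)=\mathcal E(a,q)$, that is,
\[
\sum_jp^{-j}g_j\gh_j(f)=\sum_kp^{-k}\mu_k\gh_k(q).
\]
Comparing coefficients of $g_j$ gives \eqref{eq:f}. So the series defined by \eqref{eq:f} have coefficients in $R_\ast$. They are homogeneous for $|q_k|=-2p^{n+k+1}$ and $|f_j|=-2p^{j+1}$. In particular, $f_j$ involves only monomials of size at least $p^{j-n}$.

Dualize the Koszul resolution of $\Zp$ over $\Zp[Y_0,Y_1,\dots]$ and tensor with $R_\ast$. This gives a split resolution of $R_\ast$ by cofree $\Gamma'$-comodules. By Corollary \ref{cor:typical}, $H^\ast(C)$ is therefore the cohomology of
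\begin{equation}\label{eq:big}
A'\otimes\Lambda(g_0,g_1,\dots),\qquad\partial=\sum_jf_j\otimes g_j,
\end{equation}
where $f_j$ acts on $A'$ by the transpose of multiplication.

\textbf{Step 2: reduction modulo $\mm$.} Modulo $(v_1,\dots,v_n)$, only the constants $c_{k,n+k}$ remain. By \eqref{eq:c} and (W1), they are the ghost components of a Witt vector $\xi$ over $\Zp$. Equation \eqref{eq:f} becomes $f=V^n(\xi q)$, where $V$ is the Verschiebung. We have $\xi_0=p$, and $\xi_1=(c_{1,n+1}-p^p)/p$ is a unit by Proposition \ref{prop:lift}. So $\xi$ reduces modulo $p$ to $V\xi'$, for a unit $\xi'$ in the Witt vectors of $\Fp$. By the projection formula,
\[
f\equiv V^{n+1}\bigl(\xi'\cdot(q_0^p,q_1^p,\dots)\bigr)\pmod\mm .
\]
Thus $f_0,\dots,f_n$ vanish modulo $\mm$. Moreover $f_{n+1+k}$ reduces to a unit multiple of $q_k^p$ plus a polynomial in $q_0^p,\dots,q_{k-1}^p$ without constant term. It follows that $f_{n+1},f_{n+2},\dots$ is a regular sequence in $\Fp[q_0,q_1,\dots]$, and that the $q^{[m]}$ form a basis of the quotient.

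\textbf{Step 3: eliminating $g_j$ for $j>n$.} Let $Z=A'\otimes\Lambda(g_j:j>n)$, with differential $\partial'=\sum_{j>n}f_j\otimes g_j$, and let $N=H^0(Z)$. By Step 2, $Z/\mm Z$ is exact in positive degrees. For each $i$, choose a free graded summand $G^i\subseteq Z^i$ that lifts a complement to the cycles in $Z^i/\mm Z^i$. By Nakayama's lemma, the map $(\partial',1):G^{i-1}\oplus G^i\to Z^i$ is an isomorphism for $i\geq1$. Hence $Z$ is the direct sum of $N$ and a contractible complex. In particular, $N$ is free and $N/\mm N=H^0(Z/\mm Z)$.

Pairing with the $q^{[m]}$ gives a map from $N$ to a free module. It is an isomorphism modulo $\mm$ by Step 2, and so it is an isomorphism. Let $y_m\in N$, of degree $2mp^{n+1}$, be the basis dual to the $q^{[m]}$. Dualizing the splitting of $Z$ gives
\[
R_\ast[[q]]\Big/\Bigl\{\sum_{j>n}f_j\lambda_j:\lambda_j\in R_\ast[[q]]\Bigr\}\cong\Hom_{R_\ast}(N,R_\ast)=\prod_mR_\ast\,q^{[m]} .
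\]
A monomial of size greater than $k$ pairs to zero with $y_0,\dots,y_k$ for degree reasons. So the series involving only such monomials map onto $\prod_{m>k}R_\ast q^{[m]}$. This proves (b), and it shows that $r_{i,m,k}=\langle f_iq^{[m]},y_k\rangle$.

\textbf{Step 4: the top cohomology.} The operators $f_j$ commute, so $f_0,\dots,f_n$ preserve $N$. The inclusion of $N\otimes\Lambda(g_0,\dots,g_n)$ in \eqref{eq:big} is a quasi-isomorphism, as one sees from Step 3 by filtering by exterior degree in $g_0,\dots,g_n$. Therefore
\[
\Sigma^{n+1}T=H^{n+1}(C)\cong\bigl(N/(f_0N+\dots+f_nN)\bigr)\cdot g_0\cdots g_n .
\]
Let $h_m\in T$ be the class of $y_mg_0\cdots g_n$. It has the stated degree, since $|g_j|=2p^{j+1}$. By Step 3,
\[
f_iy_k=\sum_m\langle f_iq^{[m]},y_k\rangle\,y_m=\sum_{m<k}r_{i,m,k}\,y_m .
\]
The terms with $m\geq k$ vanish because $f_i$ has no constant term. These are the relations in (c). All $r_{i,m,k}$ lie in $\mm$ by Step 2, so the generators are minimal.
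\end{proof}

\section{Integral Homotopy}\label{sec:integral}

\subsection{Connective Complex K-theory}
The module $U$ and the map $\Psi$ of \eqref{eq:Psi} are defined before localizing, so the local splittings assemble directly. We record the result for $\ku$, with $\MU$ and $\ku$ no longer localized. The splitting and the groups below agree with Lee's theorem \cite{Lee}; we add the products.

\begin{corollary}
Let $T$ be the torsion subgroup of $\THH_\ast(\ku)$. Then $\THH_\ast(\ku)=\mathbb Z[\beta]\oplus F\oplus T$ as a $\mathbb Z[\beta]$-module, where $F$ lies in odd degrees $\geq3$, the module $T$ lies in positive even degrees, and
\[
F_{2k+3}=\mathbb Z\cdot\frac{\beta^k\,d\beta}{\lcm(1,\dots,k+2)},\qquad|T_{2m}|=\frac{\lcm(1,\dots,m+1)}{m(m+1)} .
\]
Multiplication induces an injection $\Lambda^2_{\mathbb Z[\beta]}F\to T$, and $F\cdot T=T\cdot T=0$.
\end{corollary}
\begin{proof}
The map $\mathbb Z[\beta]\oplus\Sigma^{-1}U\oplus T\to\THH_\ast(\ku)$ given by $\Psi$ and the inclusion of $T$ is an isomorphism at every prime. So it is an isomorphism. The module $F=\Sigma^{-1}U$ is torsion-free, and it is generated by the forms $dm_j=\pm\frac{j}{j+1}\beta^{j-1}d\beta$. This gives the formula for $F$.

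For $D=\{1\}$, the coefficient of $u^t$ in \eqref{eq:order} counts the $k\geq1$ such that $p^k\leq t$ and $t\not\equiv0,1\pmod{p^k}$. For $t\geq2$ this number is the $p$-adic valuation of $\lcm(1,\dots,t)/(t(t-1))$. Take $t=m+1$. The assertions about products can be checked one prime at a time, where they are Corollary \ref{cor:ring}.
\end{proof}

\section{Further Questions}
By Theorem \ref{thm:main}, the order of $T$ in each degree is the same for all forms of $\BPn$. The relations of Theorem \ref{thm:torsion} involve the formal group law. We do not know whether, for $n\geq2$, the underlying graded abelian group of $T$ is independent of the form. Nor do we know whether the formal group law determines $T$ when $R$ is only an $\EE_1$- or $\EE_2$-$\MU$-algebra.

The system \eqref{eq:c} makes sense for any graded ring retraction $L\to\Zp[v_1,\dots,v_n]$. By Theorem \ref{thm:torsion}(a), its solvability is necessary for that retraction to be the unit of an $\EE_3$-$\MU$-algebra. Is it also sufficient?

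\end{document}
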